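\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\renewcommand{\thepart}{\Roman{part}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{recollection}[theorem]{Recollection}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathbf A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bh}{\mathbf h}
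\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}

\title[The Batyrev--Manin conjecture for linear quotients]{The Batyrev--Manin conjecture for linear quotients and arbitrary polarizations via optimal cocharacters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A linear quotient is a smooth projective variety obtained by dividing an open subset of a representation by a free action of a connected reductive group. We prove the Batyrev--Manin conjecture for linear quotients over number fields, with respect to \emph{every} big line bundle. One thin exceptional set serves all line bundles at once. The leading constant is a convergent sum of Tamagawa volumes, indexed by simply connected covers of the fibres of the Iitaka fibration of the adjoint class.

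The result applies to all polarizations of all quintic del Pezzo surfaces, and to moduli spaces of representations of acyclic quivers, including singular ones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{What does the Batyrev--Manin conjecture predict?}

Let $X$ be a smooth projective rationally connected variety over a number field $k$, with canonical class $K$. Let $L$ be a big line bundle with an adelic metric, and let $H_L$ be the associated height. Set
\[
a=\inf\{t\in\R\mid tL+K\in\Eff(X)\},
\]
and let $b$ be the codimension of the minimal face of the effective cone containing the \emph{adjoint class} $aL+K$. The conjecture of Batyrev and Manin \cite{BM}, in its present form \cite{BT2,LST}, predicts that if $X(k)$ is not thin, then there is a thin set $T$ such that
\begin{equation}\label{eq:BM}
\#\{x\in X(k)\smallsetminus T\mid H_L(x)\leqslant B\}\sim c\,B^a(\log B)^{b-1},\qquad c>0.
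\end{equation}

For $L=-K$, the constant is a single Tamagawa volume \cite{Pe1}. Other polarizations behave differently. The adjoint class defines a fibration, and each individual fibre may carry a positive proportion of the points. Batyrev and Tschinkel \cite{BT2} proposed that $c$ is a sum of contributions of the fibres. A proof must therefore count points on every fibre and control the sum over all of them.

The full conjecture is known mostly for varieties with a dense orbit: flag varieties \cite{FMT}, toric varieties \cite{BT1}, and equivariant compactifications of various groups \cite{CLT,GMO} (see also \cite{Eq}). Frei and Loughran \cite{FL} treated certain non-anticanonical heights on conic bundles.

\subsection{Why study linear quotients?}

A toric variety can be seen either as a compactification of a torus or as a quotient by a torus. We generalize the second description.

\begin{definition}
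A \emph{linear quotient} is a smooth projective $k$-variety $X$ of positive dimension admitting a torsor $\pi\colon Y\to X$ under a connected reductive group $G$, where $Y$ is an invariant open subset of a representation $V$ of $G$.
\end{definition}

We do not assume that $G$ is split. Such a variety may have a finite automorphism group, so that harmonic analysis on $X$ is not available.

\begin{example}[Quiver moduli]
Moduli spaces of representations of an acyclic quiver are linear quotients when semistability implies stability \cite{Ki}. Kronecker moduli spaces and spaces of point configurations arise in this way. The singular space of six points on $\PP^1$ is the Segre cubic, whose anticanonical count over $\Q$ is due to de la Bret\`eche \cite{dlB2}.
\end{example}

\begin{example}[Quintic del Pezzo surfaces]
Every quintic del Pezzo surface is a linear quotient. For anticanonical heights, the split surface was treated in \cite{dlB1} over $\Q$ and in \cite{BD,BDW} over number fields. Heath-Brown and Loughran \cite{HBL} treated Galois-general surfaces with a conic bundle over $\Q$. A multi-height count on the split surface over function fields appears in \cite{BFG}.
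\end{example}

\subsection{Counting points for an arbitrary polarization}

Let $X$ be a linear quotient and let $\Lambda$ be the dual cone of $\Eff(X)$. The adjoint class cuts out a face $F\subset\Lambda$ of dimension $b$. In \S\ref{sec:faces} we represent its Iitaka fibration by a smooth morphism $U\to Z$, where $U$ is the complement of a divisor orthogonal to $F$.

A \emph{leaf} is a finite \'etale cover $R\to U_z$, for some $z\in Z(k)$, with $R$ geometrically connected and geometrically simply connected. We call it \emph{admissible} if some point of $R(k)$ maps outside $T$. On a leaf one has $-K_R=aL$, so the metric of $L$ defines a Tamagawa measure $\omega_R$ on $R(\A)$.

\begin{thmintro}[Theorem~\ref{thm:main}]\label{thm:A}
Let $X$ be a linear quotient over a number field. There is a thin set $T\subset X(k)$ such that \eqref{eq:BM} holds for every big line bundle $L$ and every adelic metric on $L$. The constant is the convergent series
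\begin{equation}\label{eq:constant}
c=\frac1{a\,(b-1)!}\sum_R\frac{|\Br R/\Br k|}{|\Aut R|}\;\omega_R\big(R(\A)^{\Br}\big)\int_Fe^{-\pair Lt}\,d_Rt .
\end{equation}
Here $R$ runs over isomorphism classes of admissible leaves, $\Aut R$ is the group of deck transformations defined over $k$, and $d_Rt$ is normalized by the lattice dual to $\Pic R$.
\end{thmintro}

\begin{remark}[The leading constant]
Formula~\eqref{eq:constant} has the shape proposed in \cite{BT2}, with fibres replaced by their simply connected covers. Nontrivial covers do occur (Example~\ref{ex:cover}). For $L=-K$ the only leaf is $X$, and $c$ is Peyre's constant.
\end{remark}

Following Peyre \cite{Pe2}, we record all logarithmic heights of a point in one vector, which lies near $\Lambda$. Most points counted in \eqref{eq:BM} have height vector at bounded distance from $F$. Unless $L$ is proportional to $-K$, this face lies in the \emph{boundary} of $\Lambda$, and our task is to obtain asymptotics there.

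We attach to each $h\in\Lambda$ an \emph{optimal} cocharacter $\xi(h)$ of $G$. Outside a thin set, the points of height vector close to $h$ come from the part of $G(k)\backslash G(\A)$ close to $\xi(h)$, with exponential decay away from it. For $h\in F$, the weight zero part of $V$ describes the base of the Iitaka fibration. The positive weight part parametrizes the leaves, and on it we count lattice points in expanding boxes.

\begin{remark}[Origin of the ingredients]
Averaging lattice point counts over a Siegel set and discarding the cusp is Bhargava's method \cite{Bh,BSW}. Our optimal cocharacters are a constrained version of Kempf's \cite{Ke}. They are closely related to Ressayre's well covering pairs \cite{Re} and to the Levi-movability of Belkale and Kumar \cite{BK}. Lifting heights and measures to torsors goes back to Salberger \cite{Sal} and Peyre. The summation of Tamagawa numbers over twists follows Borovoi and Rudnick \cite{BR}.
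\end{remark}

\subsection{Quiver moduli and del Pezzo surfaces}

Since $L$ need only be big, Theorem~\ref{thm:A} also applies to birational contractions of $X$.

\begin{corintro}[Corollaries~\ref{cor:quiver} and \ref{cor:dP}]
Over any number field, \eqref{eq:BM} holds for every big line bundle on:
\begin{enumerate}
\item a moduli space of semistable representations of an acyclic quiver, if the dimension vector is indivisible and the stable locus has positive dimension;
\item a smooth quintic del Pezzo surface. In this case $T$ is not Zariski dense.
\end{enumerate}
\end{corintro}

\subsection{Further directions}

We obtain no error term, and we do not claim that $T$ is minimal. It would be interesting to compare $T$ with the exceptional sets of \cite{LST}. Characteristic zero is used in Part~I, so function fields are not covered.

\subsection*{Outline}

Part~I constructs optimal cocharacters and describes the leaves. Part~II proves Theorem~\ref{thm:A}. Part~III contains the applications.

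\subsection*{Notation}

We fix $(G,V,Y,X)$ as above. We write $\A$ for the ad\`eles of $k$, $\fg$ for the Lie algebra of $G$, and $X^*(G)$ for the group of $k$-characters. The space $\fa_G=\Hom(X^*(G),\R)$ is identified with the Galois invariant part of $\Hom(X^*(G_{\bar k}),\R)$.

A character $\chi$ gives a line bundle $L_\chi$ on $X$, whose sections are the functions on $Y$ with $f(gy)=\chi(g)f(y)$. One has $-K=L_{\det V}$. Since $\Pic Y=0$, the map $X^*(G)\to\Pic X$ is onto, and its kernel consists of the weights of units on $Y$. Thus
\[
\Lambda\subset\fa\coloneqq\Hom(\Pic X,\R)\subset\fa_G.
\]
The algebra spanned by the semi-invariants on $V$ is finitely generated, so $\Eff(X)$ and $\Lambda$ are rational polyhedral. The weight $\chi_f$ of a nonzero semi-invariant $f\in\bar k[V]$ is nonnegative on $\Lambda$, as one sees by multiplying the Galois conjugates of $f$.

For $\sigma\in H^1(k,G)$ we denote twists by ${}^\sigma G$, ${}^\sigma V$, ${}^\sigma Y$. Each presents $X$ as a linear quotient. The set $X(k)$ is the disjoint union of the sets ${}^\sigma G(k)\backslash{}^\sigma Y(k)$, and only finitely many $\sigma$ occur \cite[Proposition~5.3.2]{Sk}.

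\numberwithin{section}{part}
\part{The geometry of optimal cocharacters}

In this part we lift $\Lambda$ to the dominant chamber of $G$. We then use the lift to present the leaves as quotients of affine spaces.

\section{The defect of a cocharacter}

A real cocharacter $\xi$ defines gradings $V=\bigoplus V^t$ and $\fg=\bigoplus\fg^t$. We write $V^{\geqslant0}$, or $V^{\xi\geqslant0}$, for the sum of the nonnegative pieces, and $v_0$ for the component of $v$ in $V^0$. Let $P_\xi=G_\xi N_\xi$ be the parabolic subgroup with Lie algebra $\fg^0\oplus\fg^{>0}$. Let $\bar\xi$ be the linear form induced by $\xi$ on characters of $G$. We consider the projective morphism
\[
e_\xi\colon E_\xi\coloneqq G\times^{P_\xi}V^{\geqslant0}\longrightarrow V.
\]

Fix a maximal split torus $S$ and a minimal parabolic subgroup $P_0\supset S$. Let $\fa_0^+\subset\fa_0=X_*(S)_\R$ be the closed dominant chamber. The roots and the weights of $V$ cut $\fa_0^+$ into finitely many relatively open rational cones, which we call \emph{cells}. The groups $P_\xi$, $G_\xi$ and the spaces $V^0$, $V^{>0}$ depend only on the cell of $\xi$.

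\begin{definition}
The \emph{defect} of $\xi\in\fa_0^+$ is
\[
\Delta(\xi)=\int_0^\infty\big(\dim\fg^{\leqslant-t}-\dim V^{\leqslant-t}\big)\,dt=2\rho(\xi)-\sum_\varpi\max(0,-\varpi(\xi)).
\]
Here $2\rho$ is the sum of the positive roots and $\varpi$ runs over the weights of $V$, both with multiplicities. We say that $\xi$ is \emph{optimal} if $e_\xi$ is birational and $\Delta(\xi)=0$. The set of optimal cocharacters is denoted by $\Sigma$.
\end{definition}

\begin{lemma}\label{lem:defect}
If $e_\xi$ is dominant, then $\Delta(\xi)\geqslant0$. In case of equality, $\dim\fg^{-t}=\dim V^{-t}$ for all $t>0$, and $e_\xi$ is generically finite. Moreover, $\Sigma$ is a closed union of cells.
\end{lemma}

\begin{proof}
By generic smoothness, $\fg v+V^{\geqslant0}=V$ for some $v\in V^{\geqslant0}$. Since $\fg^{>-t}v\subset V^{>-t}$, the space $\fg^{\leqslant-t}$ surjects onto $V/V^{>-t}$ for $t>0$. Hence the integrand defining $\Delta$ is nonnegative, which gives the first two assertions.

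A nonnegative linear function on a cell vanishes everywhere or nowhere, so $\Sigma$ is a union of cells. Let $\xi'$ lie in the closure of the cell of $\xi\in\Sigma$. Then $e_\xi$ factors through $e_{\xi'}$, and $\Delta(\xi')=0$. Thus $e_{\xi'}$ is generically finite, of degree dividing $1$.
\end{proof}

\begin{lemma}\label{lem:open}
Let $\xi\in\Sigma$. There is a dense $G_\xi$-invariant open subset $\Omega\subset V^0$ such that $e_\xi$ maps $G\times^{P_\xi}(\Omega\times V^{>0})$ isomorphically onto an open subset $V'\subset V$. The complement of $V'$ has codimension at least two, and $V'\cap V^{\geqslant0}=\Omega\times V^{>0}$.
\end{lemma}

\begin{proof}
The morphism $e_\xi$ is \'etale at $[1,v]$ exactly when $\fg^{<0}\to V/V^{\geqslant0}$, $x\mapsto xv$, is bijective. This map is block triangular. Its diagonal blocks are square by Lemma~\ref{lem:defect}, and they depend only on $v_0$. So the \'etale locus has the stated form.

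A proper birational morphism from a variety to a normal variety is an open immersion on its \'etale locus. This locus is the full preimage of its image, and the image contains all points of codimension one.
\end{proof}

\section{Existence and uniqueness of optimal cocharacters}

Fix a rational inner product on the cocharacters of a maximal torus of $G_{\bar k}$, invariant under the Weyl group and the Galois group. Let $\mathbb K$ be an algebraic closure of $k(V)$.

\begin{recollection}[{\cite[\S2]{Ke}}]
Two rational cocharacters $\lambda,\lambda'$ of $G_{\mathbb K}$ are \emph{equivalent} if they are conjugate under $P_\lambda$. Equivalence preserves $P_\lambda$, $V^{\lambda\geqslant0}$, $\bar\lambda$ and the length $|\lambda|$. Each class has a unique representative in each maximal torus of $P_\lambda$. Any two classes have representatives in a common maximal torus.
\end{recollection}

For $v\in V(\mathbb K)$ and rational $h\in\fa_G$, let $\mathcal B(v,h)$ be the set of classes $\lambda$ with $v\in V^{\lambda\geqslant0}$ and $\bar\lambda=h$.

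\begin{lemma}\label{lem:shortest}
If $\mathcal B(v,h)$ is nonempty, it has a unique shortest element $\lambda$. If $v_0$ is the component of $v$ of weight zero for $\lambda$, then the stabilizer of $v_0$ is contained in $P_\lambda$.
\end{lemma}

\begin{proof}
In each maximal torus, $\mathcal B(v,h)$ is the set of rational points of a rational polyhedron. Up to conjugacy only finitely many polyhedra occur, so a shortest element exists. Two distinct shortest elements would have a shorter midpoint in a common torus.

We claim that $\lambda$ is also shortest in $\mathcal B(v_0,h)$. Suppose that $\mu\in\mathcal B(v_0,h)$ is shorter. Choose a representative of $\mu$ in $P_\lambda$, and $n\in N_\lambda$ such that $\mu'=n\mu n^{-1}$ commutes with $\lambda$. The space $V^{\mu'\geqslant0}$ is stable under $\lambda$ and contains $nv_0$. Hence it contains the weight zero component of $nv_0$, which is $v_0$. For small rational $\varepsilon>0$, it follows that $(1-\varepsilon)\lambda+\varepsilon\mu'$ belongs to $\mathcal B(v,h)$. It is shorter than $\lambda$, a contradiction.

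By uniqueness, the stabilizer of $v_0$ preserves the class of $\lambda$. It therefore lies in $P_\lambda$.
\end{proof}

\begin{theorem}\label{thm:optimal}
The map $\xi\mapsto\bar\xi$ is injective on $\Sigma$, and its image contains $\Lambda$. Write $\xi(h)$ for the preimage of $h\in\Lambda$. If $h$ is rational, then $\xi(h)$ is conjugate over $\mathbb K$ to the shortest element of $\mathcal B(v,h)$, where $v$ is the generic point of $V$.
\end{theorem}

\begin{proof}
All the cones involved are rational, so it suffices to treat rational points.

\emph{Existence.} Let $h\in\Lambda$. The forms $\bar\lambda$ with $v\in V^{\lambda\geqslant0}$ are the rational points of a finite union of rational polyhedral cones. This set is closed under addition, as one sees in a common torus, so it is a convex polyhedral cone. Let $\chi$ be a geometric character which is nonnegative on it. By the Hilbert--Mumford criterion \cite[Proposition~2.5]{Ki}, a positive multiple of $\chi$ is the weight of a nonzero semi-invariant. Hence $\pair\chi h\geqslant0$. By duality, $\mathcal B(v,h)$ is nonempty.

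Let $\lambda$ be its shortest element. By uniqueness, $P_\lambda$ is defined over $k(V)$. So is the representative of $\lambda$ in a maximal $k(V)$-torus of $P_\lambda$. Specializing at a general $k$-point of $V$ and conjugating, we find $\xi\in\fa_0^+$ geometrically conjugate to $\lambda$. The points of $e_\xi^{-1}(v)$ correspond to the classes in $\mathcal B(v,h)$ conjugate to $\lambda$. There is exactly one, so $e_\xi$ is birational.

In particular $\dim\fg^{<0}=\dim V^{<0}$. By Lemma~\ref{lem:shortest}, each map $\fg^{-t}\to V^{-t}$, $x\mapsto xv_0$, is injective for $t>0$. All these maps are therefore bijective, and $\Delta(\xi)=0$.

\emph{Uniqueness.} Let $\xi\in\Sigma$ and $h=\bar\xi$. Choose $m>0$ such that $m(\xi,-)$ is a character. Let $\Pi$ be the irreducible representation over $\bar k$ with this highest weight. Its highest weight line has stabilizer $P_\xi$. Lemma~\ref{lem:open} gives an equivariant morphism $V'\to G/P_\xi\subset\PP(\Pi)$.

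Since $V\smallsetminus V'$ has codimension at least two, this morphism lifts to a polynomial map $\Phi\colon V\to\Pi$ without zeros on $V'$. The lift is unique up to a scalar. Hence $\Phi(gx)=\chi(g)^{-1}g\Phi(x)$ for some geometric character $\chi$. Evaluating at a point of $\Omega$, which is fixed by $\xi$, gives $\pair\chi h=m|\xi|^2$.

Translate $v$ into $\Omega\times V^{>0}$, so that $\xi\in\mathcal B(v,h)$. Given $\mu\in\mathcal B(v,h)$, represent $\xi$ and $\mu$ in a common torus. After clearing denominators,
\[
\Phi(\mu(t)v)=t^{\,m(\xi,\mu)-\pair\chi h}\,\Phi(v),
\]
and the left side has a limit at $t=0$. Thus $(\xi,\mu)\geqslant|\xi|^2$, so $|\mu|\geqslant|\xi|$. Hence $\xi$ is shortest, and $h$ determines its geometric conjugacy class. Such a class meets $\fa_0^+$ at most once.
\end{proof}

The last assertion of the theorem shows that the cocharacters $\xi(h)$ attached to different twists of $G$ are geometrically conjugate.

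\begin{corollary}\label{cor:big}
The class $-K$ is big.
\end{corollary}

\begin{proof}
Let $h\in\Lambda$ be rational, set $\xi=\xi(h)$, and choose $y\in Y\cap V^{\geqslant0}$. By Lemma~\ref{lem:defect},
\[
\pair{-K}h=\int_0^\infty\big(\dim V^{\geqslant t}-\dim\fg^{\geqslant t}\big)\,dt.
\]
The integrand is nonnegative, because $x\mapsto xy$ is injective. If the integral vanishes, the closed orbit $N_\xi y$ is all of $y+V^{>0}$. Then $y_0$ lies in $Y$ and is fixed by $\xi$, so $\xi=0$ and $h=0$.
\end{proof}

\section{Faces, fibrations, and leaves}\label{sec:faces}

Let $F$ be a nonzero face of $\Lambda$, with linear span $\ff$. Up to a set of measure zero, $F$ is a finite union of open cones in $\ff$ on each of which $\xi(h)$ stays in one cell, for every twist of $G$. We call these cones \emph{chambers}. The map $h\mapsto\xi(h)$ is linear on a chamber.

A nonzero semi-invariant is \emph{neutral} if its weight vanishes on $F$. It suffices to test this at one point of a chamber. Let $\mathcal K\subset k(X)$ be the field of ratios of neutral semi-invariants of equal weight. It is the function field of the base of the Iitaka fibration of any class in the relative interior of $\Eff(X)\cap F^\perp$.

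\begin{proposition}\label{prop:fibration}
There are a neutral $s\in k[V]$, an affine model $Z$ of $\mathcal K$, and a smooth invariant morphism $V_s=\{s\neq0\}\to Z$, with the following properties.
\begin{enumerate}
\item The weights of the factors of $s$ in $k[V]$ span the annihilator of $\ff$ in $X^*(G)_\R$.
\item For every chamber there is a $G_\xi$-invariant open subset $O\subset\Omega\cap V_s$ such that the nonempty geometric fibres of $O\to Z$ are $G_\xi$-orbits.
\item The open subset $V''=G\times^{P_\xi}(O\times V^{>0})$ lies in $V_s$. The complement of $V''\cap Y$ has codimension at least two in every fibre of $V_s\to Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a rational $h$ in a chamber, and let $\xi=\xi(h)$. The restriction of a semi-invariant $f$ to $V^{\geqslant0}$ is nonzero, and has weight $\pair{\chi_f}h$ for $\xi$. If $f$ is neutral, this restriction depends only on $v_0$. Otherwise it vanishes on $V^0$.

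Let $D_0\subset\Omega$ be a $G_\xi$-invariant prime divisor. The closure of $G\times^{P_\xi}(D_0\times V^{>0})$ in $V$ is an invariant divisor not containing $\Omega$. Its equation is therefore neutral. Applying this to the zeros and poles of an invariant rational function, we obtain
\[
k(V^0)^{G_\xi}=\mathcal K\quad\text{inside}\quad k(V^{\geqslant0})^{P_\xi}=k(X).
\]
Rosenlicht's theorem now gives $O\to Z$ with orbits as fibres.

Choose a neutral $s$ such that the coordinates of $Z$ are regular on $V_s$. We may assume that $s$ vanishes on the divisors attached to the divisorial components of $\Omega\smallsetminus O$. We may also assume that it vanishes on every divisor contained in $V\smallsetminus Y$, since the equations of these are units on $Y$. Finally, $F^\perp$ is spanned by effective classes, so we can arrange (1).

Replace $O$ by $O\cap V_s$. Then the complement of $V''\cap Y$ in $V_s$ has codimension at least two. Shrinking $Z$ multiplies $s$ by a neutral factor, and it gives smoothness and (3). There are finitely many chambers, so the same $s$ and $Z$ can be used for all of them.
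\end{proof}

Set $U=(Y\cap V_s)/G$. Leaves are defined as in the introduction, using $U\to Z$. For a fixed chamber, set $X''=(Y\cap V'')/G$. The open set $V''$ is invariant, so it can be twisted. For each $\sigma$ we put ${}^\sigma O={}^\sigma V''\cap{}^\sigma V^0$.

\begin{construction}\label{con:W}
Fix a chamber, and let
\[
\mathcal I=\coprod_\sigma{}^\sigma G_\xi(k)\backslash{}^\sigma O(k).
\]
Let $i\in\mathcal I$ be represented by $y_0$, with image $z\in Z(k)$. We drop $\sigma$ from the notation and set
\[
W=y_0+V^{>0},\qquad W_Y=W\cap Y,\qquad M=\operatorname{Stab}_{G_\xi}(y_0),\qquad H=MN_\xi.
\]
Then $V''_z=G\times^HW$. Hence $W_Y\to X''_z$ is an $H$-torsor, and $W\smallsetminus W_Y$ has codimension at least two.

In particular $W_Y$ is geometrically simply connected. So is $W_Y/H^\circ$, where $H^\circ$ is the identity component. By purity, the cover $W_Y/H^\circ\to X''_z$ extends to a leaf $R_i\to U_z$.

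Put $X_i=\pi(W_Y(k))=H(k)\backslash W_Y(k)$. Since $G(k)$ is transitive on $(G/P_\xi)(k)$, the sets $X_i$ partition $X''(k)$.
\end{construction}

\begin{lemma}\label{lem:H}
In this situation, let $\fa_H=\Hom(X^*(H^\circ),\R)$.
\begin{enumerate}
\item The cocharacters $\xi(h)$, for $h$ in the chamber, lie in a central split torus of $M$. The image of $\fa_H\to\fa_G$ is $\ff$.
\item On $H^\circ$ one has $\det V=\det V^{>0}\cdot(\det\operatorname{Lie}H)^{-1}$.
\item Twisting $(W,H)$ identifies $H^1(k,H)$ with the set of elements of $\mathcal I$ above $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
These cocharacters are central in $G_\xi$ and act trivially on $V^0$. Hence they lie in the centre of $M$, and the image of $\fa_H$ contains $\ff$. Conversely, the factors of $s$ are nonzero constants on $W$, so their weights are trivial on $H$. This proves (1).

The space $W_Y$ has constant units and trivial Picard group, so $X^*(H^\circ)=\Pic R_i$. The two sides of (2) correspond to $-K|_{R_i}$ and $-K_{R_i}$. These agree because $U\to Z$ is smooth.

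For (3), fix a rational $h$ in the chamber. An element of $\mathcal I$ above $z$ is an isomorphism class of the following data: a $G$-torsor over $k$, and a cocharacter and a vector of the corresponding twist, jointly conjugate to $(\xi(h),y_0)$ over $\bar k$. Here we use that geometrically conjugate $k$-cocharacters are conjugate over $k$. The stabilizer of $(\xi(h),y_0)$ is $M$. So these data are classified by $H^1(k,M)=H^1(k,H)$.
\end{proof}

\part{Counting rational points: Foundations}

From now on $L$ is a big line bundle with an adelic metric. By Corollary~\ref{cor:big}, $a$ is a positive rational number. The face $F=\Lambda\cap(aL+K)^\perp$ has dimension $b$. On its span $\ff$ one has $-K=aL$.

\section{Heights and the thin set}

Complete $L$ to a basis of $\Pic(X)_\Q$ and choose adelic metrics on the other members. Taking tensor products and roots, we metrize every line bundle. This defines $\bh\colon X(k)\to\fa$ with $\pair L{\bh(x)}=\log H_L(x)$.

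Define $\ell\colon G(\A)\to\fa_G$ by $\pair\chi{\ell(g)}=\log|\chi(g)|_\A$. Let $1_\chi$ be the canonical trivialization of $\pi^*L_\chi$, and define $\eta\colon Y(\A)\to\fa_G$ by $\pair\chi{\eta(y)}=-\sum_v\log\|1_\chi(y_v)\|_v$. This map is continuous, and
\[
\eta(gy)=\eta(y)+\ell(g),\qquad\eta(y)=\bh(\pi(y))\ \text{ for }y\in Y(k).
\]
The same definitions apply to every twist. Units of $Y$ are constant on $W$, so $\eta(W_Y(\A))\subset\fa$.

\begin{construction}\label{con:T}
For every twist and every cell, the restriction of $e_\xi$ over $Y$ descends to a projective morphism to $X$. Let $f_j\colon E_j\to X$ be those which are dominant and generically finite of degree at least two. Choose a proper closed subset $X_0\subset X$ containing:
\begin{itemize}
\item the images of the descended morphisms which are not dominant;
\item the loci over which the $f_j$ are not finite;
\item the supports of finitely many effective divisors generating $\Eff(X)$;
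\item the sets $X\smallsetminus X''$, for all nonzero faces of $\Lambda$ and all their chambers.
\end{itemize}
We set $T=X_0(k)\cup\bigcup_jf_j(E_j(k))$. This thin set does not depend on $L$.
\end{construction}

\begin{lemma}\label{lem:admissible}
Fix a chamber of $F$. Admissible leaves exist, and each is isomorphic to some $R_i$. If $R_i$ is admissible, the preimage of $T$ in $W_Y(k)$ is thin. Otherwise $X_i\subset T$.
\end{lemma}

\begin{proof}
The fibres of $Y\to X$ are geometrically connected, so the preimage of $T$ in $Y(k)$ is thin. By Hilbert's irreducibility theorem, $T\neq X(k)$. Any $x\notin T$ lies in some $X_i$. By uniqueness of pointed universal covers, $R_i$ is the only leaf to which $x$ lifts. This proves the first assertion.

Let $r\in R_i(k)$ map outside $T$. Then $R_i$ does not map into $X_0$, so each $E_j\times_XR_i\to R_i$ is proper and generically finite. It has no rational section: such a section would lift the smooth point $r$, by the Lang--Nishimura argument. Since $k(R_i)$ is algebraically closed in $k(W)$, there is no rational section over $W$ either. This proves thinness. The last assertion holds by definition.
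\end{proof}

\section{A uniform estimate in the cusp}

For $\xi\in\fa_0$, let $\mathsf a(\xi)\in S(\A)$ have component $\exp(\xi/[k:\Q])$ at each infinite place and $1$ elsewhere. Thus $|\varpi(\mathsf a(\xi))|_\A=e^{\varpi(\xi)}$ for every character $\varpi$ of $S$.

\begin{recollection}[{Reduction theory, \cite[\S8]{Ar}}]\label{rec:reduction}
There are compact sets $C_P\subset P_0(\A)$ and $C_G\subset G(\A)$ such that $\mathfrak S=C_P\,\mathsf a(\fa_0^+)\,C_G$ satisfies $G(k)\mathfrak S=G(\A)$. The sets $\mathsf a(\xi)^{-1}C_P\,\mathsf a(\xi)$, for $\xi\in\fa_0^+$, lie in one compact set. For $\phi\geqslant0$,
\[
\int_{\mathfrak S}\phi(g)\,dg\ll\int_{\fa_0^+}e^{-2\rho(\xi)}\sup_{C_P\mathsf a(\xi)C_G}\phi\;d\xi .
\]
\end{recollection}

We also use Hoffman's bound: a point which satisfies finitely many homogeneous linear inequalities up to a bounded error is at bounded distance from the cone they define.

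\begin{proposition}\label{prop:cusp}
Fix $r>0$. Uniformly for $h\in\Lambda$,
\[
\#\{x\in X(k)\smallsetminus T\mid|\bh(x)-h|\leqslant r\}\ll e^{\pair{-K}h}.
\]
For every $\varepsilon>0$ there are compact sets $C_\sigma\subset{}^\sigma Y(\A)$, independent of $h$, such that all but at most $\varepsilon e^{\pair{-K}h}$ of these points lift to some ${}^\sigma Y(k)\cap\mathsf a(\xi(h))C_\sigma$.
\end{proposition}

\begin{proof}
We treat one twist at a time. Each $\pi(Y(k_v))$ is open and closed in the compact space $X(k_v)$, and $\pi$ is open. For almost all $v$, the map $Y(\mathcal O_v)\to X(k_v)$ is onto, by Lang's theorem and Hensel's lemma. Hence some compact subset of $Y(\A)$ meets every $G(\A)$-orbit. Enlarging it, we obtain a compact set $C$ such that the volume of $\{g\mid g^{-1}y\in C\}$ is bounded below by a positive constant, independently of $y$. For any set $\mathcal X\subset\pi(Y(k))$, unfolding gives
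\begin{equation}\label{eq:unfold}
\#\mathcal X\ll\int_{\mathfrak S}\#\{y\in Y(k)\mid\pi(y)\in\mathcal X,\ g^{-1}y\in C\}\,dg .
\end{equation}

Let $\mathcal X$ consist of points as in the statement. Suppose that $y$ contributes to \eqref{eq:unfold} at $g\in C_P\mathsf a(\xi)C_G$. Then $y\in\mathsf a(\xi)C'$ for a fixed compact $C'\subset Y(\A)$. Applying $\eta$ gives $|\bar\xi-h|\ll1$. By the product formula, $\varpi(\xi)\geqslant-O(1)$ whenever $y$ has a nonzero component of weight $\varpi$. So $\xi$ is at bounded distance from the cone
\[
\Gamma_y=\{\zeta\in\fa_0^+\mid y\in V^{\zeta\geqslant0}\}.
\]

Let $\Gamma$ be the union of the $\Gamma_y$ for $y\in Y(k)$ with $\pi(y)\notin T$. It is a finite union of closed polyhedral cones. By Construction~\ref{con:T} and Lemma~\ref{lem:defect}, the defect is nonnegative on $\Gamma$ and vanishes there only on $\Sigma$. Consider on $\Gamma\times\Sigma$ the function $\Delta(\zeta)+|\bar\zeta-\bar\zeta'|$. It is homogeneous, and piecewise linear for a polyhedral norm. By Theorem~\ref{thm:optimal} it vanishes only when $\zeta=\zeta'$. Checking on the extremal rays of its cones of linearity, we see that it is $\gg|\zeta-\zeta'|$. Thus, for some $\gamma>0$,
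\begin{equation}\label{eq:decay}
\Delta(\xi)\geqslant\gamma\,|\xi-\xi(h)|-O(1).
\end{equation}

Counting lattice points in each weight space gives
\[
e^{-2\rho(\xi)}\,\#\big(V(k)\cap\mathsf a(\xi)C'\big)\ll e^{-2\rho(\xi)}\prod_\varpi\max(1,e^{\varpi(\xi)})=e^{\pair{\det V}{\bar\xi}-\Delta(\xi)}.
\]
Now let $\mathcal X$ be the set of points which contribute only when $|\xi-\xi(h)|\geqslant r'$. By \eqref{eq:unfold} and \eqref{eq:decay},
\[
\#\mathcal X\ll e^{\pair{-K}h}\int_{|\zeta|\geqslant r'}e^{-\gamma|\zeta|}\,d\zeta.
\]
Taking $r'=0$ proves the first claim. Taking $r'$ large proves the second, with $C_\sigma=\bigcup_{|\zeta|\leqslant r'}\mathsf a(\zeta)C'$.
\end{proof}

\begin{corollary}\label{cor:tail}
There is $\gamma>0$ such that, for all $t\in\fa$,
\[
\#\{x\in X(k)\smallsetminus T\mid|\bh(x)-t|\leqslant1\}\ll e^{a\pair Lt-\gamma\dist(t,F)}.
\]
\end{corollary}

\begin{proof}
The heights attached to the chosen generators of $\Eff(X)$ are bounded below outside $T$. So the count is zero unless $t$ is at bounded distance from $\Lambda$. On the polyhedral cone $\Lambda$ one has $\pair{aL+K}h\gg\dist(h,F)$. Now apply Proposition~\ref{prop:cusp}.
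\end{proof}

\section{Tamagawa volumes of leaves}

\begin{recollection}\label{rec:descent}
Let $J$ be a connected linear $k$-group, and let $\mathcal W\to\mathcal R$ be a $J$-torsor over a smooth variety.
\begin{enumerate}
\item There is an exact sequence $\Pic\mathcal W\to\Pic J\to\Br\mathcal R\to\Br\mathcal W$ \cite[Theorem~2.8]{BoD}. Evaluation of the resulting Brauer classes at a point agrees with the pairing between $\Pic J$ and the class of the fibre \cite[Proposition~2.9]{CTX}.
\item The sequence of pointed sets $H^1(k,J)\to\bigoplus_vH^1(k_v,J)\to\Hom(\Pic J,\Q/\mathbb Z)$ is exact (Kottwitz, see \cite[Theorem~3.1]{CTX}).
\item The Tamagawa number is $\tau(J)=|\Pic J|/|\ker^1(k,J)|$, where $\ker^1$ denotes the locally trivial classes. This is Sansuc's formula \cite[\S10]{San}, combined with the proof of Weil's conjecture completed by Kottwitz \cite{Ko} and Chernousov. Both sides are unchanged on dividing $J$ by its unipotent radical.
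\end{enumerate}
\end{recollection}

Let $R=R_i$. Then $\bar k[R]^\times=\bar k^\times$ and $\Pic R_{\bar k}=X^*(H^\circ_{\bar k})$. By Lemma~\ref{lem:H}, $-K_R=aL$ in $\Pic(R)_\Q$. The metric of $L$ therefore gives local measures $\omega_v$ on $R(k_v)$, as in \cite[\S2]{Pe1}. Let $\mathsf L(s)=\prod_v\mathsf L_v(s)$ be the Artin $L$-function of $\Pic R_{\bar k}$, with $\mathsf L_v=1$ at infinite places. Let $\mathsf L^*$ be its leading coefficient at $s=1$. We set
\[
\omega_R=|\operatorname{disc}k|^{-\dim R/2}\,\mathsf L^*\prod_v\mathsf L_v(1)^{-1}\omega_v .
\]
By the product formula, this does not depend on the chosen isomorphism between powers of $-K_R$ and $L$.

The left Tamagawa measure $dg$ of $H^\circ(\A)$ is defined with the inverse convergence factors. Let $dw$ be the Haar measure on $W(\A)$ for which $W(k)$ has covolume one. For $f\in C_c(W_Y(\A))$, put $f^\flat(w)=\int_{H^\circ(\A)}f(g^{-1}w)\,dg$. We view $f^\flat$ as a function on $R(\A)$, extended by zero. The translation invariant volume form on $W$ trivializes the pullback of $K_R$. Integration along the fibres thus gives
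\begin{equation}\label{eq:fibre}
\int_{W(\A)}f(w)\,e^{-a\pair L{\eta(w)}}\,dw=\int_{R(\A)}f^\flat\,d\omega_R .
\end{equation}
In particular $\omega_R$ is well defined. Removing a closed subset of codimension at least two from $R$ removes a null set from $R(\A)$, and does not change $\Br R$.

Define the \emph{mass} of $i$, a priori possibly infinite, by
\[
m_i=\frac{\tau(H^\circ)}{[H(k):H^\circ(k)]}\;\omega_R\big(\text{image of }W_Y(\A)\big)>0 .
\]

\begin{lemma}\label{lem:mass}
For every admissible leaf $R$,
\[
\sum_{i\,:\,R_i\simeq R}m_i=\frac{|\Br R/\Br k|}{|\Aut R|}\,\omega_R\big(R(\A)^{\Br}\big).
\]
\end{lemma}

\begin{proof}
Fix one pair $(W,H)$ giving $R$, and put $\pi_0=H/H^\circ$. Then $\Aut R=\pi_0(k)$. By Lemma~\ref{lem:H}(3), the indices in the sum are the classes in $H^1(k,H)$ with trivial image in $H^1(k,\pi_0)$. These are the orbits of $\pi_0(k)$ on $H^1(k,H^\circ)$. The stabilizer of a class $\nu$ is ${}^\nu H(k)/{}^\nu H^\circ(k)$ \cite[I.5.5]{Se1}. The sum therefore equals
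\[
\frac1{|\Aut R|}\sum_{\nu\in H^1(k,H^\circ)}\tau({}^\nu H^\circ)\;\omega_R\big(\text{image of }{}^\nu W_Y(\A)\big).
\]

Each ${}^\nu W_Y$ is the complement of a subset of codimension at least two in an affine space. It has trivial Picard group, and its Brauer group is $\Br k$. By Recollection~\ref{rec:descent}(1), $\Pic({}^\nu H^\circ)\simeq\Br R/\Br k$ for every $\nu$.

By (1) and (2), the images in the last sum cover exactly $R(\A)^{\Br}$, up to a null set. A point in the image for $\nu$ lies in the images for precisely those classes which are locally equal to $\nu$. Their number is $|\ker^1(k,{}^\nu H^\circ)|$, and this number is the same for each of them. By (3), their Tamagawa numbers add up to $|\Br R/\Br k|$.
\end{proof}

\section{Counting along a ray}

\begin{recollection}\label{rec:sieve}
Consider integral points in coordinate boxes centred at the origin, all of whose sides tend to infinity, at unrelated rates.
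\begin{enumerate}
\item A thin subset of $k^n$ has density zero. Indeed, modulo each of infinitely many primes, its integral points omit a fixed positive proportion of the residue classes \cite[Theorem~3.6.2]{Se2}.
\item Let $F_1,F_2\in\mathbb Z[x_1,\dots,x_n]$ be coprime over $\Q$. The upper density of the points at which $F_1$ and $F_2$ have a common prime factor $p>p_0$ tends to zero as $p_0\to\infty$. This is Ekedahl's sieve, in the form of \cite[Lemma~5.1]{Po}.
\end{enumerate}
\end{recollection}

Fix a point $h$ of a chamber of $F$, not necessarily rational. For $u\geqslant0$ write $\mathsf a_u=\mathsf a(u\xi(h))$. It belongs to $H^\circ(\A)$ for every $i$, by Lemma~\ref{lem:H}. Let $|\det g|$ denote the modulus of $g\in H(\A)$ acting on $W(\A)$.

\begin{lemma}\label{lem:boxes}
Assume that $R_i$ is admissible. For $f\in C_c(W_Y(\A))$ and $g\in H^\circ(\A)$,
\[
\lim_{u\to\infty}\frac1{|\det(g\mathsf a_u)|}\sum_{\substack{w\in W_Y(k)\\\pi(w)\notin T}}f(\mathsf a_u^{-1}g^{-1}w)=\int_{W(\A)}f(w)\,dw .
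\]
The normalized sum is $O(\sup|f|)$, uniformly in $u$, when $g$ and the support of $f$ stay in compact sets.
\end{lemma}

\begin{proof}
Take $y_0$ as the origin of $W$. All weights of $\xi(h)$ on $W$ are positive, and $\mathsf a_u^{-1}g\,\mathsf a_u$ stays bounded. The points in the sum therefore lie in a fixed lattice, and in a box of volume $O(|\det\mathsf a_u|)$ whose sides tend to infinity. This gives the bound.

For $f\in C_c(W(\A))$, the analogous normalized sum over all of $W(k)$ is a Riemann sum, so it converges to the integral. By Lemma~\ref{lem:admissible} and Recollection~\ref{rec:sieve}(1), removing the preimage of $T$ does not change the limit.

By uniform approximation, it remains to treat $f=f_{\mathcal S}\otimes\bigotimes_{v\notin\mathcal S}1_{W_Y(\mathcal O_v)}$, with $\mathcal S$ a finite set of places. Replace $W_Y(\mathcal O_v)$ by $W(\mathcal O_v)$ at all places above primes $p>p_0$. We obtain a function in $C_c(W(\A))$, whose integral tends to that of $f$ as $p_0\to\infty$. The set $W\smallsetminus W_Y$ is contained in the zero locus of two coprime polynomials. Their norms are coprime polynomials on the restriction of scalars of $W$ to $\Q$. By Recollection~\ref{rec:sieve}(2), the upper limit of the error in the normalized sum also tends to zero as $p_0\to\infty$.
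\end{proof}

Choose a linear projection $\pr\colon\fa\to\ff$ with $L\circ\pr=L$. For $\psi\in C_c(\ff)$ with $\psi\geqslant0$, and for $t\in\ff$, set
\[
\mathcal N_\psi(t)=e^{-a\pair Lt}\sum_{x\in X(k)\smallsetminus T}\psi\big(\pr\bh(x)-t\big).
\]
For $t'\in\fa$ one has $\dist(t',F)\gg|t'-\pr t'|+\dist(\pr t',F)$. Summing Corollary~\ref{cor:tail} over $\ker(\pr)$, we find $\gamma>0$ with
\begin{equation}\label{eq:dominated}
\mathcal N_\psi(t)\ll_\psi e^{-\gamma\dist(t,F)}.
\end{equation}
Moreover, the points with $|\bh(x)-\pr\bh(x)|>r$ contribute $O_\psi(e^{-\gamma r})$ to $\mathcal N_\psi(t)$.

\begin{proposition}\label{prop:ray}
For every admissible leaf $R$, pullback of line bundles identifies $\Hom(\Pic R,\R)$ with $\ff$. For every $h$ in a chamber of $F$,
\begin{equation}\label{eq:ray}
\lim_{u\to\infty}\mathcal N_\psi(uh)=\sum_{R_i\text{ admissible}}m_i\int_\ff\psi(t)\,e^{a\pair Lt}\,d_{R_i}t<\infty .
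\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: a weighted count.} Fix $i$ with $R_i$ admissible. Choose $f\in C_c(W_Y(\A))$ with $f\geqslant0$ and $f^\flat\leqslant1$. Choose $\theta\in C_c(H^\circ(k)\backslash H^\circ(\A))$ with $0\leqslant\theta\leqslant1$. Consider
\[
I(u)=e^{-au\pair Lh}\int_{H^\circ(k)\backslash H^\circ(\A)}\theta(g\mathsf a_u^{-1})\sum_{\substack{w\in W_Y(k)\\\pi(w)\notin T}}f(g^{-1}w)\,\psi(\pr\eta(w)-uh)\,dg .
\]
Unfolding gives
\begin{equation}\label{eq:weights}
I(u)=e^{-au\pair Lh}\sum_{\substack{w\in H^\circ(k)\backslash W_Y(k)\\\pi(w)\notin T}}\kappa_u(w)\,\psi\big(\pr\bh(\pi(w))-uh\big),
\end{equation}
where $\kappa_u(w)=\int_{H^\circ(\A)}\theta(g\mathsf a_u^{-1})f(g^{-1}w)\,dg$ lies in $[0,1]$. Each point of $X_i\smallsetminus T$ occurs $[H(k):H^\circ(k)]$ times in \eqref{eq:weights}.

Let $\delta(g)=|\det\operatorname{Ad}g|_\A$ on $H^\circ(\A)$. Then $d(g\mathsf a_u)=\delta(\mathsf a_u)^{-1}dg$, and $d_rg=\delta(g)\,dg$ is the right Tamagawa measure. Lemma~\ref{lem:H} gives $|\det g|\,\delta(g)^{-1}=e^{a\pair L{\ell(g)}}$. Substitute $g\mathsf a_u$ for $g$, and apply Lemma~\ref{lem:boxes} to the function $w\mapsto f(w)\psi(\pr\eta(w)+\ell(g))$. By dominated convergence,
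\begin{equation}\label{eq:limit}
\lim_{u\to\infty}I(u)=\int_{H^\circ(k)\backslash H^\circ(\A)}\theta(g)\,e^{a\pair L{\ell(g)}}\int_{W(\A)}f(w)\,\psi\big(\pr\eta(w)+\ell(g)\big)\,dw\,d_rg .
\end{equation}

\emph{Step 2: the lower bound.} The image of $d_rg$ in $\fa_H=\Hom(\Pic R_i,\R)$ is $\tau(H^\circ)$ times the normalized Lebesgue measure. The map $\ell$ factors through the surjection $\fa_H\to\ff$. Suppose that this surjection has a nonzero kernel. For suitable $f$ and $\psi$, the right side of \eqref{eq:limit} then tends to infinity as $\theta$ increases to $1$. This contradicts \eqref{eq:weights} and \eqref{eq:dominated}. So $\fa_H=\ff$, which is the first assertion.

As $\theta$ increases to $1$, formula \eqref{eq:fibre} now shows that \eqref{eq:limit} increases to
\[
\tau(H^\circ)\int_{R_i(\A)}f^\flat\,d\omega_{R_i}\cdot\int_\ff\psi(t)\,e^{a\pair Lt}\,d_{R_i}t .
\]
The supremum over $f$ is $[H(k):H^\circ(k)]$ times the $i$-th term of \eqref{eq:ray}. The sets $X_i$ are disjoint. Hence the lower limit of $\mathcal N_\psi(uh)$ is at least the right side of \eqref{eq:ray}, which is finite by \eqref{eq:dominated}.

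\emph{Step 3: the upper bound.} Let $\varepsilon>0$. For $r$ large, discarding the points with $|\bh(x)-\pr\bh(x)|>r$ changes $\mathcal N_\psi(uh)$ by at most $\varepsilon$. The remaining points satisfy $|\bh(x)-uh|\ll1$. By Proposition~\ref{prop:cusp}, at the cost of another $\varepsilon$, we may assume that they have lifts $y\in{}^\sigma Y(k)\cap\mathsf a_uC_\sigma$, with $C_\sigma$ compact and independent of $u$.

For $u$ large, the product formula forces the components of $y$ of negative weight to vanish. The component $y_0$ is a rational point in a fixed compact set, so it takes finitely many values. Since $\pi(y)\notin T$, we have $\pi(y)\in X''$, and Lemma~\ref{lem:open} gives $y_0\in{}^\sigma O(k)$. So only finitely many indices $i$ occur, and their leaves are admissible.

Translate by finitely many elements of ${}^\sigma G_\xi(k)$, which commute with $\mathsf a_u$. Since $W_Y$ is closed in $Y$, we obtain for each of these $i$ a compact set $C\subset W_Y(\A)$ such that the points in question lift to $W_Y(k)\cap\mathsf a_uC$. Enlarge $C$ using representatives in $M(k)$ of $H(k)/H^\circ(k)$. Then every $H^\circ(k)$-orbit above such a point meets $\mathsf a_uC$.

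Choose $f$ with $f^\flat=1$ on $C$. If $w\in\mathsf a_uC$ and $f(g^{-1}w)\neq0$, then $\mathsf a_u^{-1}g$ lies in a fixed compact set, because the action is proper. Since $\mathsf a_u$ is central in $M$, the element $g\mathsf a_u^{-1}$ lies in the product of $N_\xi(\A)$ with a fixed compact set. As $N_\xi(k)\backslash N_\xi(\A)$ is compact, we can choose $\theta$ equal to $1$ at all these elements. Then $\kappa_u(w)=1$.

By \eqref{eq:weights} and Step~2, the upper limit of the contribution of $X_i$ to the remaining sum is at most the $i$-th term of \eqref{eq:ray}. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\section{The asymptotic formula}

\begin{theorem}\label{thm:main}
Let $T$ be as in Construction~\ref{con:T}. For every big line bundle $L$ with an adelic metric, the series \eqref{eq:constant} converges to a positive number $c$, and \eqref{eq:BM} holds.
\end{theorem}

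\begin{proof}
Fix a Lebesgue measure $dt$ on $\ff$, and define $m$ by
\[
m\,dt=\sum_{R\text{ admissible}}\frac{|\Br R/\Br k|}{|\Aut R|}\,\omega_R\big(R(\A)^{\Br}\big)\,d_Rt .
\]
By Lemmas~\ref{lem:admissible} and \ref{lem:mass} and Proposition~\ref{prop:ray}, we have $0<m<\infty$. Moreover, for almost every $h\in F$,
\[
\mathcal N_\psi(uh)\longrightarrow m_\psi\coloneqq m\int_\ff\psi(t)\,e^{a\pair Lt}\,dt .
\]
For $h\in\ff\smallsetminus F$ the limit is zero, by \eqref{eq:dominated}.

Disintegrate $dt$ along $L$. Since $L$ is big, the slice $F\cap\{L=1\}$ is compact. Its volume is
\[
v_F=\frac1{(b-1)!}\int_Fe^{-\pair Lt}\,dt .
\]
The function $e^{-\gamma\dist(h,F)}$ is integrable on the hyperplane $\{L=1\}\subset\ff$. Up to a constant, it dominates $\mathcal N_\psi(uh)$ for $u\geqslant1$. Hence the integral of $\mathcal N_\psi$ over $\{L=u\}$ is asymptotic to $m_\psi v_Fu^{b-1}$. The region $\{L\leqslant1\}$ contributes a finite amount to the following integral, by \eqref{eq:dominated}. Therefore
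\[
J_\psi(u)\coloneqq\int_{\pair Lt\leqslant u}e^{a\pair Lt}\,\mathcal N_\psi(t)\,dt\sim\frac{m_\psi v_F}a\,e^{au}u^{b-1}.
\]

Take $\psi$ of integral one, supported where $|\pair Lt|\leqslant\varepsilon$. The left side of \eqref{eq:BM} lies between $J_\psi(\log B-\varepsilon)$ and $J_\psi(\log B+\varepsilon)$. As $\varepsilon\to0$ we have $m_\psi\to m$. This gives \eqref{eq:BM} with $c=mv_F/a$, which is \eqref{eq:constant}.
\end{proof}

\part{Counting rational points: Applications}

We now apply Theorem~\ref{thm:main} to the examples of the introduction. As usual, the invariants $a$ and $b$ of a line bundle on a singular variety are those of its pullback to a resolution.

\section{Quiver moduli}

Let $Q$ be an acyclic quiver, $d$ an indivisible dimension vector, and $\vartheta$ a stability parameter with $\vartheta(d)=0$. Let $\mathcal M^\vartheta$ be King's projective moduli space of $\vartheta$-semistable representations \cite{Ki}. It may be singular.

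\begin{corollary}\label{cor:quiver}
Assume that the stable locus of $\mathcal M^\vartheta$ has positive dimension. There is a thin set outside which \eqref{eq:BM} holds for every adelically metrized big line bundle on $\mathcal M^\vartheta$.
\end{corollary}

\begin{proof}
Since $d$ is indivisible, there is a small rational perturbation $\vartheta'$ of $\vartheta$ with $\vartheta'(d)=0$ and $\vartheta'(e)\neq0$ for all $0<e<d$. Then $\vartheta'$-semistable representations are stable. Hence $\mathcal M^{\vartheta'}$ is a linear quotient, with group $(\prod_j\mathrm{GL}_{d_j})/\mathbb G_m$.

The $\vartheta'$-stable locus contains the $\vartheta$-stable locus and lies in the $\vartheta$-semistable one. We thus have a birational morphism $\mathcal M^{\vartheta'}\to\mathcal M^\vartheta$. Include its exceptional locus in the closed set $X_0$ of Construction~\ref{con:T}, and apply Theorem~\ref{thm:main} to the pullback of the line bundle.
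\end{proof}

For the $n$-subspace quiver, this covers $(\PP^1)^n/\!/\mathrm{PGL}_2$ for all $n\geqslant4$, over any number field.

\section{Quintic del Pezzo surfaces}

\begin{corollary}\label{cor:dP}
Let $X$ be a smooth quintic del Pezzo surface over a number field. There is a proper closed subset of $X$ outside which \eqref{eq:BM} holds, with the constant \eqref{eq:constant}, for every adelically metrized big line bundle.
\end{corollary}

\begin{proof}
The split surface is $(\PP^1)^5/\!/\mathrm{PGL}_2$. It is a linear quotient, with $V=(k^2)^{\oplus5}$ and $G=(\mathrm{GL}_2\times\mathbb G_m^5)/\mathbb G_m$. Its automorphism group is $\mathfrak S_5$, which permutes the factors \cite[\S3.1]{Sk}. This action lifts to $(G,V,Y)$. Hence every form of the surface is a linear quotient.

It remains to see that no morphism $f_j$ occurs in Construction~\ref{con:T}. If $\xi$ is central, $e_\xi$ is a closed immersion. Otherwise, over $\bar k$, each of the five summands of $V^{\geqslant0}$ is zero, the plane, or one fixed line. If $e_\xi$ is dominant, no summand is zero and at most one is the line. Then $e_\xi$ is birational or a $\PP^1$-bundle.
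\end{proof}

\section{Two examples of the leading constant}

\begin{example}[Infinitely many fibres]
Let $X$ be a quintic del Pezzo surface with a conic bundle of fibre class $C$. Let $L=-K+nC$ with $n\geqslant1$. Then $a=1$, and the adjoint class is $nC$. By the Hodge index theorem $F$ is a ray, so $b=1$. The admissible leaves are the smooth conics of the pencil which have a rational point, with finitely many exceptions. The count is asymptotic to $cB$, where $c$ is the sum of their Peyre constants for the height $H_L$.
\end{example}

\begin{example}[Infinitely many covers]\label{ex:cover}
Let $\mu_2$ act on $\PP^5$ by changing the signs of three coordinates. The quotient is a toric Fano variety with terminal singularities. Let $X$ be a projective toric resolution, and let $L$ be the pullback of a Cartier multiple of the anticanonical class. The adjoint class is rigid, and is supported on all the exceptional divisors. Thus $Z$ is a point, and $U$ agrees up to codimension two with the smooth locus of $\PP^5/\mu_2$. Its geometric fundamental group has order two. The leaves are the quadratic twists of its double cover, so \eqref{eq:constant} is a series indexed by $k^\times/k^{\times2}$.
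\end{example}

\end{document}
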